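\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tu}{\tilde u}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}

\title{The finite-size correction for minimum-cost matching\\ with random costs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Give the edges of $K_n$, $n$ even, independent exponential rate one costs, and let $C(K_n)$ be the cost of the cheapest perfect matching. We prove that
$\E\, C(K_n)=\frac{\pi^2}{12}+\frac{\kappa}{n}+O(n^{-1-\delta})$ for some $\delta>0$, where $\kappa$ is an explicit series with one term for each odd cycle length. This confirms the replica prediction of M\'ezard and Parisi (1987), as corrected by Parisi and Rati\'eville (2002). The best previous estimate had an error of order $(\log n)/n$. We also find the $1/n$ term for matchings of every size, for other cost distributions including the uniform one, and for $G_{n,p}$ with $p$ constant.
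\end{abstract}

\section{Introduction}
For several classical optimization problems with independent random costs, the expected optimum converges to an explicit constant. Once the constant is known, one asks how it is approached. For the minimum spanning tree of $K_n$ with uniform $[0,1]$ costs, Frieze \cite{F85} showed that the limit is $\zeta(3)$. Cooper, Frieze, Ince, Janson and Spencer \cite{CFIJS} found the next two terms.

For perfect matchings in $K_{n,n}$ with exponential rate one costs, the question has a complete answer. Aldous \cite{A01} proved that the limit is $\zeta(2)$. The exact value $\sum_{i\le n}i^{-2}$, conjectured by Parisi, was established by Linusson and W\"astlund \cite{LW} and by Nair, Prabhakar and Sharma \cite{NPS}. Recently W\"astlund \cite{W26} gave a recursion for the whole distribution, and Mordant \cite{Mo} proved a central limit theorem for uniform costs.

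Less is known when the graph has odd cycles. Let $C(G)$ be the minimum cost of a perfect matching of $G$. Unless stated otherwise, the costs are independent exponentials of rate one. M\'ezard and Parisi \cite{MP85} predicted that $\E\,C(K_n)\to\pi^2/12$, and this also follows from the work of Aldous. The sharpest estimate we know of is due to W\"astlund \cite{W08}: for even $n$,
\begin{equation}\label{Wbound}
\frac{\pi^2}{12}<\E\,C(K_n)<\frac{\pi^2}{12}+\frac{\log n}{n}.
\end{equation}
Frieze and Johansson \cite{FJ} adapted his method to $G_{n,p}$ and obtained the value $(1+o(1))\pi^2/(12p)$ for $np\gg\log^2n$. The method is exact for $K_{n,n}$. For $K_n$ it gives only bounds, because an augmenting path may return to its starting vertex and close an odd cycle.

This obstacle disappears in the linear relaxation. Add at each vertex a loop whose cost is exponential of rate $1/2$. Minimize the cost of a nonnegative edge weighting in which every vertex has degree one, loops counting twice. W\"astlund \cite{W10} proved that the optimum $C^{\rm LP}_n$ satisfies
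\begin{equation}\label{LP}
\E\,C^{\rm LP}_n=\sum_{i=1}^n\frac{(-1)^{i-1}}{i^2}=\frac{\pi^2}{12}+O(n^{-2}).
\end{equation}
So what is missing is the price of integrality.

Physicists have had a prediction for a long time. M\'ezard and Parisi \cite{MP87} computed the $1/n$ term by the replica method, and Parisi and Rati\'eville \cite{PR} corrected the computation. The answer involves a sum, over odd $r$, of integrated traces of the $r$th power of an integral operator. See \cite{LPS,LMPS} for its interpretation in terms of cycles and for its dependence on the cost distribution. To write it out in our normalization, define for $0\le L\le\infty$
\begin{equation}\label{kappa}
\kappa(L)=\sum_{r\text{ odd}}\frac1{2r}\int_{(-\infty,L]^r}\Big(\min_{1\le i\le r}(x_i+x_{i+1})\Big)_+\ \prod_{i=1}^r\frac{dx_i}{1+e^{x_i}},
\end{equation}
where $x_{r+1}=x_1$, and put $\kappa=\kappa(\infty)$. The term $r=1$ of $\kappa$ equals $\pi^2/12$. A rough numerical evaluation, which the proofs do not use, gives $\kappa\approx1.13$.

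\begin{conjecture}[\cite{MP87,PR}]\label{conj}
As $n\to\infty$ through even values, $n\big(\E\,C(K_n)-\pi^2/12\big)$ tends to $\kappa$ for exponential costs, and to $\kappa-\zeta(3)$ for uniform $[0,1]$ costs.
\end{conjecture}

We prove the conjecture, with a power saving in the error.

\begin{theorem}\label{th1}
There is a constant $\delta>0$ such that, for even $n$,
$$\E\,C(K_n)=\frac{\pi^2}{12}+\frac{\kappa}{n}+O(n^{-1-\delta}).$$
\end{theorem}

By \eqref{LP}, the expected integrality gap of the relaxation is therefore $(\kappa+o(1))/n$. The proof covers matchings of every size. Let $c(n,k)$ be the expected cost of the cheapest matching with $k$ edges in $K_n$.

\begin{theorem}\label{th2}
Uniformly for $1\le k\le n/2$,
$$c(n,k)=\sum_{\substack{1\le a\le b\le n\\ a+b>2(n-k)}}\frac1{ab}\ +\ \frac{1}{2(n-k)}\,\kappa\Big(\log\frac{n}{n-2k}\Big)+O(n^{-1-\delta}).$$
\end{theorem}

Our last result includes the uniform case of Conjecture \ref{conj}. It also adds a second term to the formula of \cite{FJ} when $p$ is constant.

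\begin{theorem}\label{th3}
Let $n$ be even. Suppose that the costs are independent copies of a variable $X\ge0$ of finite variance, with $\Pr(X\le x)=x+\beta x^2/2+O(x^3)$ as $x\to0$. Then
$$\E\,C(K_n)=\frac{\pi^2}{12}+\frac{\kappa-(1+\beta)\zeta(3)}{n}+O(n^{-1-\delta}).$$
For exponential rate one costs and fixed $0<p\le1$,
$$\E\,C(G_{n,p})=\frac{\pi^2}{12p}+\frac{\kappa+(p^{-1}-1)\zeta(3)}{pn}+O(n^{-1-\delta}).$$
\end{theorem}
In the second statement the expectation is over the graph and the costs, and $C(G)=0$ if $G$ has no perfect matching.

\section{Proof of Theorems \ref{th1} and \ref{th2}}
\subsection{Outline of the proof}
We write $c(n,k)$ as a sum of increments $c(N,k')-c(N-1,k'-1)$. Each increment is a harmonic sum plus an excess. The excess is governed by the number of unmatched vertices that lie on a profitable odd cycle (Lemma \ref{excess}).

When at least $N^\theta$ vertices are unmatched, we find the expectation of this number (Lemma \ref{bulk}). A first moment count gives the series \eqref{kappa}, provided that the graph left after deleting the cycle is typical. The cycle may be long, so this needs an argument. We show that if deleting it affected many vertices, then its unmatched vertex would be matched almost at once. This happens only $O(\log N)$ times in expectation.

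When fewer than $N^\theta$ vertices are unmatched, we show that the excess is negligible (Lemma \ref{endgame}). Here we use the fact that all nearly optimal matchings almost coincide (Lemma \ref{unique}).

Several tools are borrowed. The extra vertex of small weight comes from \cite{BCR,W08}. The exposure process is a variant of those in \cite{W08,FJ}. The model with a price for unmatched vertices, and its limit law $F$, are from \cite{W12}. Lemma \ref{unique} is a quantitative version for $K_n$ of the asymptotic essential uniqueness of \cite{A01}. Its proof uses conditioning on a dual solution as in \cite{DFM}, and the usual isolation argument.

\subsection{Proof details}
We multiply costs by $N$ and use a Poisson model. Let $G$ have $N$ vertices. The costs of the edges joining two given vertices form a Poisson process of rate $1/N$ on $(0,\infty)$. The loops at a vertex form one of rate $1/(2N)$. When vertices are added or deleted, the rates stay the same. Matchings use no loops, and only the cheapest of any parallel edges. We compute expected numbers of edge configurations by the Mecke formula \cite{LP}, that is, by inserting the edges and integrating against their intensity. The letter $\delta$ denotes a positive constant that may decrease from line to line.

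Almost surely the costs are linearly independent over $\mathbb Q$. Let $M_k$ be the cheapest $k$-matching, let $C_k$ be its cost, and put $T_k=C_k-C_{k-1}$. Throughout,
$$j=N-2k,\qquad h_i=1+\tfrac12+\dots+\tfrac1i,\qquad \mu=\log^4N.$$
We use the standard facts that $M_k$ is obtained from $M_{k-1}$ by one augmenting path, that $T_k$ increases with $k$, and that every edge of $M_k$ costs at most $T_k$.

\begin{lemma}\label{paths}
With probability $1-e^{-\Omega(\log^2N)}$, every matching that misses at least two vertices has an augmenting path whose new edges have total cost at most $\mu$. In particular $T_k\le\mu$ for all $k\le N/2$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the graph of edges of cost at most $d=\log^2N$. By the Chernoff bounds, the following hold with the stated probability.
\begin{enumerate}
\item[(i)] All degrees lie between $0.9d$ and $1.1d$.
\item[(ii)] If $1\le|U|\le N/20$ and $|U'|\le2|U|$, then $U\times U'$ contains fewer than $d|U|/4$ adjacent pairs.
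\item[(iii)] Any two disjoint sets of size at least $N/20$ are joined by an edge.
\end{enumerate}
Extend the matching by dummy pairs until at most one vertex is left, and discard that vertex. Put one vertex of each pair on the left and the other on the right, so that every vertex has at least $d/4$ neighbors on the opposite side. A random choice achieves this with positive probability.

Draw an arc from one pair to another if the left vertex of the first is adjacent to the right vertex of the second. By (ii), out-neighborhoods and in-neighborhoods double in size until they reach $N/20$. By (iii), a dummy pair then lies on a directed cycle of length $O(\log N)$. The part of this cycle from one dummy pair to the next is the required path.
\end{proof}

The variables below have second moments that are polynomial in $N$. We therefore ignore events of probability $e^{-\Omega(\log^2N)}$ when taking expectations.

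Let $\tau^k_f=C_k(G)-C_{k-1}(G-f)$ and $L_k=N^{-1}\sum_f\tau_f^k$. Then
\begin{equation}\label{tele}
c(N,k)-c(N-1,k-1)=\frac{\E L_k}{N}.
\end{equation}
A new vertex is covered by the cheapest $k$-matching exactly when it has an edge to some $f$ of cost less than $\tau_f^k$. Form $G^*$ by adding a vertex $*$ of weight $\lambda$. This means that its edges have rate $\lambda/N$ and its loops have rate $\lambda^2/(2N)$. The other vertices have weight one. The vertex $*$ is missed with probability $\E e^{-\lambda L_k}$, so
\begin{equation}\label{ghost}
\E L_k=\lim_{\lambda\to0}\lambda^{-1}\Pr(M_k(G^*)\text{ covers }*).
\end{equation}

We now describe an exposure process for $G$ or $G^*$. The costs form a single Poisson process. The ends of the edges receive independent vertex labels, with probabilities proportional to weight. We keep a set $A$ of \emph{revealed} vertices, initially empty. We know all costs, and the label of every end whose label is in $A$. The other ends are \emph{blank}. Their labels are independent, and are distributed on the complement of $A$ in proportion to weight. The \emph{split graph} is obtained by giving every blank end a private vertex.

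At the start of round $k$, the matching $M_{k-1}$ has no blank ends and is the cheapest $(k-1)$-matching of the split graph. The cheapest $k$-matching of the split graph is obtained from it by an augmenting path, which we call a \emph{proposal}. The cost of the proposal is the resulting increase in cost. Only its two extreme ends can be blank. We read their labels, one at a time in a fixed order, and add them to $A$.
\begin{itemize}
\item If both ends were blank and have the same label $u$, there is a \emph{collision} at $u$. We let $\chi_u$ be the cost of the proposal, and we make a new proposal.
\item Otherwise the proposal is a genuine augmenting path. It produces $M_k$, and the round ends.
\end{itemize}
We continue as long as there is a proposal, and we put $\chi_u=\infty$ if $u$ never collides. Revealing a vertex can only destroy matchings of the split graph. So the proposals have increasing costs, and those of round $k$ lie in $[T_{k-1},T_k]$.

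Let $B_k$ be the set of vertices that are revealed but unmatched after round $k$. All of them have collided. In $G$, a proposal made when $i$ vertices are unrevealed is a collision with probability at most $1/i$. The total number $Z$ of collisions therefore satisfies
\begin{equation}\label{Z}
\E Z\le h_N,\qquad \E e^Z=O(N^2).
\end{equation}
In particular we may assume that $Z\le\log^2N$. Define the \emph{excess}
$$\Delta(N,k)=\E L_k-(h_N-h_j).$$

\begin{lemma}\label{excess}
Always $\Delta(N,k)\ge0$. If $j\ge\log^3N$, then $\Delta(N,k)=\E|B_k|/j+O(\mu/j^2)$.
\end{lemma}
\begin{proof}
The processes for $G$ and $G^*$ agree until a proposal uses an edge at $*$, and $*$ is revealed during that proposal. In the first $k$ rounds such an edge costs at most $T_k(G)$. A collision at $*$ needs two such ends, so it has probability $O(\lambda^2)$. Thus in \eqref{ghost} we may ask instead that $*$ be revealed by the end of round $k$.

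If $i$ ordinary vertices have been revealed and $*$ has not, then the next vertex revealed is $*$ with probability $\lambda/(N-i+\lambda)$. So the cases $i<N$ contribute
$$\sum_{i=0}^{N-1}\frac{\Pr(2k+|B_k|>i)}{N-i}=\E\big[h_N-h_{j-|B_k|}\big]$$
to the limit. In the case $i=N$, the process for $G$ reveals at least $N-1$ vertices in $k$ rounds. This case contributes at most $\E[T_k\one\{Z\ge j-1\}]$. The lemma now follows from \eqref{Z}.
\end{proof}

For real $\ell$, put $x_1=x_{r+1}=\ell$ and define
$$S(\ell)=\frac12\sum_{r\text{ odd}}\int_{(-\infty,\ell]^{r-1}}\Big(\min_{1\le i\le r}(x_i+x_{i+1})\Big)_+\ \prod_{i=2}^r\frac{dx_i}{1+e^{x_i}}.$$
This function is nondecreasing and vanishes for $\ell\le0$. Rotating the variables in \eqref{kappa} so that $x_1$ is the largest gives
\begin{equation}\label{kS}
\kappa(L)=\int_0^L\frac{S(\ell)}{1+e^\ell}\,d\ell.
\end{equation}
We will see in Lemma \ref{kernel} that $S(\ell)=O((1+\ell)^2)$, so that $\kappa$ is finite. The two main estimates are as follows.

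\begin{lemma}\label{bulk}
For every $\theta>0$ there is $\delta>0$ such that, if $j\ge N^\theta$ and $\ell=\log(N/j)$, then
$$\frac{j}{N+j}\,S(\ell-N^{-\delta})-O(N^{-\delta})\le\E|B_k|\le\frac{j}{N+j}\,S(\ell+N^{-\delta})+O(N^{-\delta}).$$
\end{lemma}

\begin{lemma}\label{endgame}
There are $0<\theta<1/2$ and $\delta>0$ such that $\Delta(N,k)=O(N^{-\theta-\delta})$ whenever $j\le N^\theta$.
\end{lemma}

\subsection{Calculating $c(n,k)$}
Put $n'=2(n-k)$. We apply \eqref{tele} for $j=n-2k,\dots,n-k-1$, with $N=n'-j$ vertices and $(N-j)/2$ matching edges. Note that $n/2\le N\le n$. The terms $(h_N-h_j)/N$ add up to the double sum in Theorem \ref{th2}.

By Lemma \ref{endgame}, the excesses with $j\le N^\theta$ contribute $O(n^{-1-\delta})$. For the others we use Lemmas \ref{excess} and \ref{bulk}. Up to $O(n^{-1-\delta})$, the total contribution of the excesses lies between the two sums
$$\frac1{n'}\sum_{j}\frac{1}{n'-j}\,S\Big(\log\frac{n'-j}{j}\pm n^{-\delta}\Big),$$
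taken over the values $j\ge1$ in our range. On this range $S$ is monotone and $O(\log^2n)$. So we may replace the sums by integrals and remove the shifts, at a further cost of $O(n^{-1-\delta})$. The substitution $j=n'/(1+e^\ell)$ and \eqref{kS} now give $\kappa(\log\frac n{n-2k})/n'$. This proves Theorem \ref{th2}.

By induction on $n$, the sum of $1/(ab)$ over all $a,b\le n$ with $a+b>n$ equals $\sum_{i\le n}i^{-2}$. For $k=n/2$ the double sum in Theorem \ref{th2} is therefore
$$\frac12\sum_{i\le n}\frac1{i^2}+\frac12\sum_{n/2<i\le n}\frac1{i^2}=\sum_{i\le n}\frac{(-1)^{i-1}}{i^2}=\frac{\pi^2}{12}+O(n^{-2}).$$
This proves Theorem \ref{th1}. It remains to prove Lemmas \ref{bulk} and \ref{endgame}.

\subsection{Prices and odd cycles}
Let $s\ge0$. The \emph{value} of a matching at \emph{price} $s$ is its cost plus $s$ times the number of vertices it misses. Let $W(H)$ be the least value in a graph $H$, attained by $M(H)$. Thus $M(H)=M_k(H)$ when $T_k<2s<T_{k+1}$. We exclude the countably many prices at which ties occur.

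The matchings $M(H)$ and $M(H-f)$ are equal or differ by one alternating path starting at $f$. Put
$$v_f^H=W(H)-W(H-f)\in[-s,s],\qquad \Lambda_H(x)=\frac1N\sum_{f\in H}(x+v_f^H)_+,\qquad\Lambda_H=\Lambda_H(s).$$
As a function of the price, $v_f^H$ is continuous and piecewise linear, with slopes $\pm1$. The slope is $+1$ when $M(H-f)$ misses fewer vertices than $M(H)$.

If $u$ is a new vertex and $x\le s$, then $v_u^{H+u}\ge x$ exactly when $u$ has no edge to any $f$ of cost less than $x+v_f^H$. Hence
\begin{equation}\label{cav}
\Pr(v_u^{H+u}\ge x\mid H)=e^{-\Lambda_H(x)}.
\end{equation}
For $x=s$ this is the probability that $u$ is unmatched.

Suppose that $M(H)$ misses $u$. Form $H^u$ by adding a twin $\tu$ with the same edges as $u$, where a loop at $u$ becomes an edge $u\tu$. The \emph{gain} at $u$ is $\gamma(H)=W(H)+s-W(H^u)\ge0$.

\begin{lemma}\label{twin}
Suppose that $M(H)$ misses $u$.
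\begin{enumerate}
\item[(a)] If $\gamma(H)>0$, then an optimum of $H^u$ is obtained by augmenting $M(H)$ along a path from $u$ to $\tu$. In $H$ this path is an odd cycle $O_u$ through $u$, possibly a loop.
\item[(b)] If $g\ne u$ and $M(H-g)$ also misses $u$, then $\gamma(H-g)=\gamma(H)$. If this gain is positive, the two cycles are the same.
\item[(c)] $\gamma(H)=(2s-\chi_u)_+$, where $\chi_u$ refers to the exposure process for $H$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let each of $H_1,H_2$ be $H$ or, in case (b), $H-g$. Suppose that $\gamma(H_1)>0$. An optimum of $H_1^u$ covers both twins, and $M(H_2)$ covers neither. Consider the paths that start at $u$ and $\tu$ in their symmetric difference.

If these paths are distinct, one of them avoids $g$. Exchanging along it gives matchings of $H_1^u$ and $H_2^u$ that each cover only one twin. Then $W(H_1^u)+W(H_2)+s\ge W(H_1)+W(H_2)+2s$, which contradicts $\gamma(H_1)>0$.

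So one path joins $u$ to $\tu$, and exchanging along it shows that $\gamma(H_2)\ge\gamma(H_1)$. When $H_1=H_2$ there is equality, so the exchanged matchings are optimal. This gives (a). When $H_1\neq H_2$, symmetry gives $\gamma(H-g)=\gamma(H)$. The two cycles then have the same alternating cost, so they coincide by linear independence. This gives (b).

If $2s<\chi_u$, then $u$ is still unrevealed after all proposals of cost less than $2s$. At that point $M(H)$ minimizes the cost minus $2s$ times the size in the split graph. Every matching of $H^u$ gives a matching of the split graph, so $\gamma(H)=0$. For $2s$ slightly above $\chi_u$, the proposal that collided shows that $\gamma(H)>0$. By (a), a positive gain has slope $2$ in $s$ for as long as $u$ is unmatched. This gives (c).
\end{proof}

Let $B(s)$ be the set of vertices missed by $M(G)$ that have positive gain. By (c), these are the unmatched vertices with $\chi_u<2s$.

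\subsection{The distribution of the $v_f$}
Fix $\theta>0$ and let $0\le s\le(1-\theta)\log N$. We write $X\simeq Y$ if $X-Y=O(N^{-\delta})$. An event holds \emph{typically} if it fails with probability $O(N^{-\delta})$. In both cases $\delta$ may depend on $\theta$, and the bounds are uniform in $s$.

Define $q=q(s)\in(0,1]$ and a function $F$ on the real line by
$$s=\frac{\log(1/q)}{1+q},\qquad F(x)=\frac{1+q}{1+e^{(1+q)x}}.$$
The map $s\mapsto\log(1/q)$ is bi-Lipschitz, and $s\le\log(1/q)\le s+1/e$. Also $F(-s)=1$, $F(s)=q$ and $F'(x)=-F(x)F(-x)$.

\begin{lemma}\label{field}
Let $H$ be the Poisson graph on $m$ vertices, where $|m-N|\le\sqrt N$, and let $\rho(x)=N^{-1}|\{f:v_f^H\ge x\}|$. Typically
$$\sup_{|x|\le s}|\Lambda_H(x)+\log F(x)|\simeq0,\qquad\int_{-s}^s|\rho-F|\simeq0,\qquad \frac1{N^2}\sum_{f\ne g}|v_f^H-v_f^{H-g}|\simeq0.$$
\end{lemma}
\begin{proof}
\emph{Deleting a vertex.} Fix $g$, and put
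$$d(H,H-g)=\frac1N\Big(s+v_g^H+\sum_{f\neq g}|v_f^H-v_f^{H-g}|\Big).$$
A new vertex $u$ is unmatched in $H+u$ if its edges avoid a certain set of intensity $\Lambda_H$. It is unmatched in $H-g+u$ if they avoid a set of intensity $\Lambda_{H-g}$. The symmetric difference of these sets has intensity $d=d(H,H-g)$, and at least half of it lies outside the set of smaller intensity.

On the other hand, deleting $g$ changes the status (matched or unmatched) of at most one other vertex. By symmetry this vertex is $u$ with probability at most $1/m$. Thus
\begin{equation}\label{stab}
\E\big[e^{-\min(\Lambda_H,\Lambda_{H-g})}(1-e^{-d/2})\big]\le1/m.
\end{equation}

\emph{A second moment.} Let $\phi_H(x)=e^{-\Lambda_H(x)}$ and $\e=N^{-\theta/2}$. Let $\psi$ be the $1$-Lipschitz function equal to $1$ below $s+3$ and to $0$ above $s+4$. Fix $f\ne g$ and $|x|\le s$, and consider
\begin{equation}\label{cov}
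\E\big[\psi(\Lambda_H)\,(\one\{v_f^H\ge x\}-\phi_H(x))\,(\one\{v_g^H\ge x\}-\phi_H(x))\big].
\end{equation}
Let $H'=H-f-g$. By \eqref{stab} and Markov's inequality, the following holds outside an event of probability $O(\e)$: if $\Lambda_H$ or $\Lambda_{H'}$ is at most $s+4$, then $d(H,H'+f)$, $d(H'+f,H')$ and $d(H'+g,H')$ are all at most $\e$. Moreover, given $H'+g$, the events $v_f^H\ge x$ and $v_f^{H'+f}\ge x$ differ with probability at most $d(H'+g,H')$. The same holds with $f$ and $g$ interchanged.

So, with an error of $O(\e)$, we may replace $\Lambda_H,\phi_H,v_f^H,v_g^H$ in \eqref{cov} by $\Lambda_{H'},\phi_{H'},v_f^{H'+f},v_g^{H'+g}$. Given $H'$, the last two factors are then independent, and they have mean zero by \eqref{cav}. Hence \eqref{cov} is $O(\e)$. Now sum over $f,g$ and integrate over $x$. Writing $\phi=\phi_H$, we find that typically
\begin{equation}\label{self}
\Lambda_H\le s+3\quad\text{implies}\quad\int_{-s}^s|\rho-\phi|\simeq0.
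\end{equation}

\emph{Solving for $\phi$.} Suppose that the conclusion of \eqref{self} holds. Since $\Lambda_H(x)=\int_{-x}^s\rho$, we have $\phi(-s)=1$ and $\phi'(x)=-\phi(x)\rho(-x)$. So the derivative of $\phi(x)+\phi(-x)$ has $L^1$ norm $\simeq0$. With $b=1+\phi(s)$, it follows that $\phi(x)+\phi(-x)\simeq b$ uniformly. Consequently $\phi(0)\simeq b/2$, and
$$(1/\phi)'=(b+R)/\phi-1\qquad\text{for some function $R$ with }\int_{-s}^s|R|\simeq0.$$
Solving this linear equation in both directions from $x=0$ gives
$$\log\phi(x)\simeq\log\frac{b}{1+e^{bx}}\qquad\text{uniformly for }|x|\le s.$$
At $x=s$ this says that $s\simeq\log(1/\phi(s))/(1+\phi(s))$. Hence $\log\phi(s)\simeq\log q$, and the first two claims follow. In particular $\Lambda_H\le s+1$.

Finally we remove the hypothesis in \eqref{self}. As a function of the price, $\Lambda_H$ is $3$-Lipschitz and vanishes at $0$. Typically \eqref{self} holds at all of the $O(\log N)$ nonnegative prices $s,s-1,s-2,\dots$. Induction from the smallest of these shows that the hypothesis holds at each one. The third claim now follows from \eqref{stab}, since $d=O(s)$.
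\end{proof}

\begin{lemma}\label{clock}
If $j\ge N^\theta$, then typically $L_k\simeq\log(N/j)$. Typically $M(G)$ misses $Nq(1+O(N^{-\delta}))$ vertices. The expected number of collisions with cost in $[2s-\eta,2s]$ is $O(\eta+N^{-\delta})$.
\end{lemma}
\begin{proof}
Adding a vertex of weight one and using symmetry, we get $\E e^{-L_k}=(j+1)/(N+1)$. Put $X=L_k-\log\frac{N+1}{j+1}$. Lemma \ref{excess} and \eqref{Z} give $\E[e^{-X}-1+X]=\E X=O(\mu/j)$. This proves the first claim.

The set of covered vertices grows with $k$, also after a pendant edge is attached at $f$. So $\tau_f^k$ increases with $k$. Suppose that $M(G)$ has $k$ edges. A pendant edge that lowers $C_k$ also lowers $W$. One that lowers $W$ lies in an optimum with at most $k+1$ edges. Thus
\begin{equation}\label{sand}
\tau_f^k\le s+v_f^G\le\tau_f^{k+1},\qquad\text{and so}\qquad L_k\le\Lambda_G\le L_{k+1}.
\end{equation}
Typically $\Lambda_G\simeq\log(1/q)$. Apply the first claim, with $\theta/2$ for $\theta$, to the values of $j$ nearest to $Nq(1\pm N^{-\delta'})$ for a small $\delta'>0$. Monotonicity then gives the second claim.

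By the second claim and \eqref{Z}, the proposals with cost in $[2s-\eta,2s]$ are typically made while the number $i$ of unrevealed vertices lies in a fixed range with $\sum1/i=O(\eta+N^{-\delta})$. This gives the third claim.
\end{proof}

\subsection{Proof of Lemma \ref{bulk}}
Let $O$ be an odd cycle with vertices $u=u_1,\dots,u_r$. Since $r$ is odd, there are unique numbers $y_i$ such that $u_iu_{i+1}$ costs $y_i+y_{i+1}$. Put $Y=\sum y_i$. The matching along $O$ that misses only $u_i$ costs $Y-y_i$. Augmenting around $O$ from $u$ back to $u$ costs $2y_1$. We use the coordinates
$$t=s-y_1,\qquad x_i=y_i+t.$$
Then $x_1=s$, and the costs are nonnegative when $x_i+x_{i+1}\ge2t$ for all $i$.

The map from $(t,x_2,\dots,x_r)$ to the costs has Jacobian $2$. For $r\ge3$ there are $(N)_r/2$ rooted cycles, where $(N)_r$ is the falling factorial, and each has intensity $N^{-r}$. For $r=1$ there are $N$ loops of intensity $1/(2N)$. So in the new coordinates rooted $r$-cycles have intensity $(N)_rN^{-r}$. Define
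$$\omega_r(t)=\int_{[-s,s]^{r-1}}\prod_{i=1}^r\one\{x_i+x_{i+1}\ge2t\}\prod_{i=2}^rF(x_i)\,dx_i.$$
Integrating over $t$ and rescaling the $x_i$ by $1+q$ gives
\begin{equation}\label{bs}
b(s):=q\sum_{r\text{ odd}}\int_0^s\omega_r(t)\,dt=\frac{q}{1+q}\,S(\log(1/q)).
\end{equation}

\begin{lemma}\label{kernel}
For $0\le t\le s$ we have $\omega_r(t)=O(1+s)\,e^{-r(q+\min(t,1))/12}$. Hence $S(\ell)=O((1+\ell)^2)$.
\end{lemma}
\begin{proof}
For $|x|\le s$ let $Kg(x)=\int_{-s}^s\one\{x+z\ge2t\}F(z)g(z)\,dz$, so that $\omega_r(t)\le(K^{r-1}1)(s)$. Put $g(x)=F(t-x)\le2$. Then $K1\le2sg$, and
$$Kg(x)=\int_{t-x\le z\le s-t}F(z+t)F(-z)\,dz.$$
Since $F(z+t)\le F(z)$ and $F(z)F(-z)=-F'(z)$, we get $Kg\le(g-q)_+\le(1-q/2)g$.

For $z\ge0$ we also have $F(z+t)\le e^{-t/2}F(z)$. At least half of $\int_{t-x}^\infty(-F')=g(x)$ comes from $z\ge0$. So $Kg\le\frac12(1+e^{-t/2})g\le(1-\min(t,1)/6)g$. These two bounds give the first claim, and \eqref{bs} gives the second.
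\end{proof}

\begin{lemma}\label{lower}
$\E|B(s)|\ge b(s)-O(N^{-\delta})$.
\end{lemma}
\begin{proof}
Insert a cycle $O$ with $t>0$ and all $x_i\le s$. Let $H=G-V(O)$, and call an edge from $O$ to $H$ \emph{external}. The \emph{net cost} of an external edge at $u_i$ is its cost minus $x_i$. Consider three conditions.
\begin{enumerate}
\item[(i)] No external edge ending at $f\in H$ has net cost less than $v_f^H$.
\item[(ii)] No two external edges ending at distinct $f,g\in H$ have total net cost less than $v_f^H+v_g^{H-f}$.
\item[(iii)] No other edge or loop within $V(O)$ costs less than $2s$.
\end{enumerate}
Assume them. Regard the external edges as pendant edges of $H$ carrying their net costs, with no price on their free ends. An alternating path contains at most two of them. So by (i) and (ii), no set of them improves on $M(H)$.

By (iii), and because $s\ge x_i=y_i+t$, the optimum of $G$ has value at least $W(H)+Y+t\nu$. Here $\nu$ is the number of vertices of $O$ not matched along $O$, and $\nu\ge1$ by parity. The value $W(H)+Y+t$ is attained by leaving $u$ unmatched. In the same way $W(G^u)\ge W(H)+Y+y_1$, and this is attained by augmenting around $O$. Thus $u\in B(s)$ and $O_u=O$. In particular, different rooted cycles satisfying the conditions give different members of $B(s)$.

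Given $H$, condition (i) has probability $\exp(-\sum_i\Lambda_H(x_i))$. Given (i), condition (ii) fails with probability at most $r^2N^{-2}\sum_{f\ne g}(v_g^{H-f}-v_g^H)^2$, and (iii) fails with probability $O(r^2s/N)$. Let $r\le N^{\delta'}$, where $\delta'>0$ is small enough. By Lemma \ref{field}, all three conditions hold with probability at least $(1-O(N^{-\delta}))\,q\prod_{i\ge2}F(x_i)$. By Lemma \ref{kernel}, the terms $r>N^{\delta'}$ contribute $O(N^{-\delta'}\log^2N)$ to \eqref{bs}. Summing over $r\le N^{\delta'}$ proves the lemma.
\end{proof}

\begin{lemma}\label{upper}
Every interval of length $N^{-\theta/3}$ in $[0,(1-\theta)\log N]$ contains a price $s$ at which $\E|B(s)|\le b(s)+O(N^{-\delta})$.
\end{lemma}
\begin{proof}
Let $D(s)$ consist of $B(s)$ together with all vertices $g$ for which $M(G-g)$ covers a member of $B(s)$. We first show that
\begin{equation}\label{kill}
\int_0^\infty\E\big[e^{-\Lambda_G}|D(s)|\big]\,ds=O(\log N).
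\end{equation}
Add a vertex $w$ of weight one and let the price increase. An edge $wg$ becomes useful when $s+v_g^G$ passes its cost. While $g\in D(s)$, this threshold grows at rate $2$. With probability $e^{-\Lambda_G}$, no other edge at $w$ is useful yet. In that case the optimum of $G+w$ changes from $M(G)$ to $M(G-g)+wg$. So $w$ becomes matched at the same moment as some $u\in B(s)$.

Just before this moment $u$ has positive gain in $G+w$. By Lemma \ref{twin}(c), it has collided in the process for $G+w$. By \eqref{Z} and symmetry, $w$ becomes matched together with a collided vertex with probability at most $h_{N+1}/(N+1)$. The event we described has probability $2/N$ times the integral in \eqref{kill}. This proves \eqref{kill}.

Typically $e^{-\Lambda_G}\ge q/2$, and $Nq=\Omega(N^\theta)$. So by \eqref{kill} and Markov's inequality, the given interval contains a price $s$ at which typically $|D(s)|\le N^{1-\theta/3}$. Fix this price.

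Let $u\in B(s)$ and $H=G-V(O_u)$. If $g\notin D(s)$, then by Lemma \ref{twin}(b) both $M(G)$ and $M(G-g)$ miss $u$ and match the rest of $O_u$ along the cycle. Hence $g\in H$ and $v_g^H=v_g^G$. It follows that $\Lambda_H(x)\ge\Lambda_G(x)-2s|D(s)|/N$. By Lemma \ref{field} there is $\eta=N^{-\delta}$ such that typically, for all $u\in B(s)$ at once,
\begin{equation}\label{env}
e^{-\Lambda_H(x)}\le e^\eta F(x)\qquad\text{for all }|x|\le s.
\end{equation}
By \eqref{Z}, the atypical cases contribute $O(N^{-\delta})$ to $\E|B(s)|$.

The cycle $O_u$ has $2t=2s-\chi_u$. So by Lemma \ref{clock}, the cycles with $t<\sqrt\eta$ also contribute $O(N^{-\delta})$.

We count the remaining cycles. Optimality of $M(G)$ implies that $x_i\le s$, since otherwise it would be cheaper to miss $u_i$ than $u$. It also implies condition (i) in the proof of Lemma \ref{lower}, since otherwise it would be cheaper to match $u_i$ into $H$. As \eqref{env} depends only on $H$, the expected number of remaining cycles is at most
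$$q\sum_{r\text{ odd}}\int_{\sqrt\eta\le t\le s}e^{\eta r}\omega_r(t)\,dt\le b(s)+O(\sqrt\eta\,\log^2N),$$
by Lemma \ref{kernel}.
\end{proof}

We now prove Lemma \ref{bulk}, using the preceding lemmas with $\theta/2$ in place of $\theta$. Define $s_0$ by $q(s_0)=j/N$, and let $\eta=N^{-\delta'}$ with $\delta'>0$ small. Put $s^+=s_0+\eta$. Choose $s^-\in[s_0-2\eta,s_0-\eta]$ by Lemma \ref{upper}, or put $s^-=0$ if $s_0<2\eta$. By Lemma \ref{clock}, typically $2s^-<T_k<2s^+$. In that case
$$|B(s^+)|-Z'\le|B_k|\le|B(s^-)|+Z',$$
where $Z'$ counts the collisions with cost in $[2s^-,2s^+]$. Lemma \ref{clock} gives $\E Z'\simeq0$. Lemma \ref{bulk} follows from Lemmas \ref{lower} and \ref{upper}, equation \eqref{bs} and the monotonicity of $S$.\qed

\subsection{Nearly optimal matchings}
\begin{lemma}\label{unique}
Let $N$ be even. Call a matching \emph{good} if it misses at most $N^{0.02}$ vertices and costs at most $C_{N/2}+N^{0.02}$. With probability $1-O(N^{-0.02}\log N)$, any two good matchings differ in $O(N^{0.97})$ edges.
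\end{lemma}
\begin{proof}
Let $x$ be the optimum of the linear relaxation on $G$. It consists of disjoint edges of weight $1$ and odd cycles of weight $1/2$. Orienting these gives a permutation $\pi$ such that $x$ is half the sum of the edges $v\pi(v)$.

Let $y$ be the optimal dual solution of least Euclidean norm. The \emph{reduced cost} of an edge $vv'$ is its cost minus $y_v+y_{v'}$. It is nonnegative, and it vanishes on the support of $x$. By convexity, adding or deleting edges of positive reduced cost changes neither $x$ nor $y$. So, given the edges of reduced cost zero, the others form a Poisson process on the region of positive reduced cost.

We claim that $\max|y_v|=O(\log^3N)$. Let $U_t=\{v:y_v\ge t\}$ and $U'_t=\{v:y_v\le-t\}$. Costs are nonnegative, so $\pi$ maps $U'_t$ into $U_t$. In the graph $\Gamma$ of Lemma \ref{paths}, the neighbors of $U_t$ lie in $U'_{t-d}$. Properties (i)--(iii) of $\Gamma$ give
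$$|U_{t-d}|\ge|U'_{t-d}|\ge\min(2|U_t|,\,0.6N).$$
Since $U_t$ and $U'_t$ are disjoint for $t>0$, the claim follows by iteration.

By \eqref{Wbound} and \eqref{LP}, $C_{N/2}$ exceeds the cost of $x$ by $O(\log N)$ in expectation. So with probability $1-O(N^{-0.02}\log N)$, every good matching has total reduced cost at most $\mu N^{0.02}$.

Put $\e=N^{-0.05}$. Call an edge $e$ \emph{flexible} if some feasible $x'$ with $x'_e\le x_e-1/2$ costs at most $2\e$ more than $x$. As a function of the cost of $e$, the optimum has slopes in $\{1,1/2,0\}$, so it has at most two breakpoints. The cost of a flexible edge is within $4\e$ of one of them. The expected number of flexible edges is therefore $O(N\e)=O(N^{0.95})$.

Form $G'$ from $G$ by adding independent extra edges with reduced cost in $[\e,2\e]$, at $N^{-1/2}$ times the usual intensity. This multiplies the intensity by $1+N^{-1/2}$ on a region of total intensity at most $N\e$. So the total variation distance between $G$ and $G'$ is $O(\sqrt\e)$.

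Suppose that $G$ has a good matching $M$, of total reduced cost at most $\mu N^{0.02}$, with $M(v)\ne\pi(v)$ for at least $N^{0.97}$ covered vertices $v$. We show that $G'$ then has $\Omega(N^{0.97})$ flexible edges with conditional probability $1-o(1)$. By Markov's inequality, this proves the lemma.

The injection $v\mapsto\pi^{-1}(M(v))$ arranges the vertices with $M(v)\neq\pi(v)$ into cycles and at most $N^{0.02}$ paths. Put $m=\lceil N^{0.85}\rceil$. Discard the paths with fewer than $m$ vertices. Cut the remaining paths, and the cycles of length at least $m$, into segments of between $m$ and $2m$ vertices. Then discard every segment or short cycle on which the edges $vM(v)$ have total reduced cost more than $\e$. We have lost $O(m\mu N^{0.02}/\e)=o(N^{0.97})$ vertices.

On a remaining short cycle we can replace $\pi(v)$ by $M(v)$ throughout. So all of its edges $v\pi(v)$ are flexible.

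Now take a remaining segment $v_1,v_2,\dots$. Suppose that $a<b$ and that an extra edge joins $v_b$ to $\pi(v_a)$. Send $v_i$ to $M(v_i)=\pi(v_{i+1})$ for $a\le i<b$, and send $v_b$ to $\pi(v_a)$. This new permutation shows that $v_i\pi(v_i)$ is flexible for $a\le i\le b$.

To find such extra edges, divide the segment into at most $\mu/\e$ classes, on each of which $y$ varies by at most $\e$. The classes of size at least $m\e/(2\mu)$ contain at least half of the segment. In such a class, let $v_a$ be in the first third and $v_b$ in the last third. Then
$$y_{v_b}+y_{\pi(v_a)}\ge y_{v_a}+y_{\pi(v_a)}-\e\ge-\e.$$
So every reduced cost in $[\e,2\e]$ corresponds to a nonnegative cost for this pair. The expected number of suitable extra edges for the class is
$$\Omega\big((m\e/\mu)^2\,\e N^{-3/2}\big)=\Omega(N^{0.05}/\mu^2).$$
With probability $1-o(1)$ every such class receives one. Then $v\pi(v)$ is flexible for every $v$ in the middle third of every such class.
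\end{proof}

\subsection{Proof of Lemma \ref{endgame}}
Put $\alpha=1/500$ and $a=(1-\alpha)\log N$. Call an edge \emph{cheap} if it costs less than $a$. Throughout this section $j\le N^{\alpha/4}$.

\begin{lemma}\label{cheap}
With probability $1-O((j+1)N^{-\delta})$, we have $T_k\ge2a+1$ and no vertex missed by $M_{k-1}$ has a cheap edge.
\end{lemma}
\begin{proof}
Choose $k_1$ with $J=N-2k_1=N^{\alpha/2}+O(1)$, and let $s=(1-\alpha/2)\log N-1$. By Lemma \ref{clock}, the optimum at price $s$ typically has fewer than $k_1$ edges. In that case $T_k\ge2s\ge2a+1$.

Fix a vertex $u$, and compute $L_{k_1}$ and $\tau_f^{k_1}$ in $G-u$. Apart from a term $O(Ja/N)$ for loops, the expected number of ends of cheap edges at vertices missed by $M_{k_1}$ is
\begin{equation}\label{ends}
N\,\E\Big[e^{-L_{k_1}}\cdot\frac1N\sum_f(a-\tau_f^{k_1})_+\Big].
\end{equation}
By \eqref{sand} and Lemma \ref{field}, the second factor is typically at most $\int_{-s}^{a-s}(1-F)+O(N^{-\delta})\simeq0$. It is always at most $a$. The first factor is typically $(1+O(N^{-\delta}))J/N$, and its mean is exactly $J/N$. So the atypical cases carry only a fraction $O(N^{-\delta})$ of that mean. Hence \eqref{ends} is $O(JN^{-\delta})$.

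By Lemma \ref{bulk}, typically $B_{k_1}=\emptyset$. Then after round $k_1$ these ends are blank and $J$ vertices are unrevealed. A given blank end is still blank when $i$ vertices are unrevealed with probability at most $\prod_{i<i'\le J}(1-1/i')=i/J$. So it is blank after round $k-1$ with probability at most $(j+2)/J$.

Let $I$ be the number of unrevealed vertices at the start of the proposal that reveals the label of this end. Given $I$, that proposal is a collision with probability at most $1/I$. Also $\E[1/I]\le h_J/J$, because $\Pr(I\le i)\le i/J$. Thus the end lies at a vertex missed by $M_{k-1}$ with probability at most $(j+2+h_J)/J$. Multiplying by the expected number of ends proves the lemma.
\end{proof}

We next bound the growth of the excess in round $k$. A vertex revealed in this round is at least the $(2k-1)$th to be revealed. The vertex $*$ is the $(2k-1)$th or the $2k$th with probability at most $\lambda/(j+2)+\lambda/(j+1)$. If it is revealed in round $k$ in a later position, then $B_k(G^*)\ne\emptyset$. As in Lemma \ref{excess}, it follows that
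\begin{equation}\label{inc}
\Delta(N,k)-\Delta(N,k-1)\le\limsup_{\lambda\to0}\lambda^{-1}\Pr\big(*\text{ is first covered in round $k$, and }B_k(G^*)\ne\emptyset\big).
\end{equation}

Suppose that this event occurs, and let $u\in B_k(G^*)$. Let the augmenting path of round $k$ start with an edge from $*$ to $f$ of cost $\xi$, and let it end at $w$. Its cost is
$$T^*=\xi+C_{k-1}(G-f)-C_{k-1}(G)<T_k,$$
where $T_k$ refers to $G$. For each $f$ the edge at $*$ has intensity $\lambda/N$, and we may assume that $\xi\le T_k\le\mu$. So the following cases together contribute $O((j+1)N^{-\delta})$ to \eqref{inc}: that $w=f$, that $T^*>T_k-N^{-\alpha}$, or that Lemma \ref{cheap} fails.

In the remaining case, apply Lemma \ref{twin} to $G^*$ and $G$ at a price slightly above $T^*/2$. The optima are then $M_k(G^*)$ and $M_{k-1}(G)$. We find that $G$ satisfies the following event $\cE=\cE(u,w,f)$, with $u,w,f$ distinct.
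\begin{enumerate}
\item[(i)] $M_{k-1}(G)$ misses $u$ and $w$, while $M_{k-1}(G-f)$ misses $u$ and covers $w$.
\item[(ii)] One odd cycle $O$ through $u$ is alternating for both of these matchings, and augmenting around it costs at most $T_k-N^{-\alpha}$.
\item[(iii)] Neither $u$ nor $w$ has a cheap edge, and $2a+1\le T_k\le\mu$.
\end{enumerate}
This case contributes at most $\mu N^2\,\Pr(\cE)$ to \eqref{inc}.

\begin{lemma}\label{four}
$\Pr(\cE)=O(N^{-2-\alpha})$.
\end{lemma}
\begin{proof}
Let $H=G-u-w$. The \emph{row} of a vertex outside $H$ is the Poisson process of its edges to $H$. A row has no cheap edge with probability $O(N^{-1+\alpha})$. So the case in which $O$ is a loop has probability $O(\mu N^{-3+2\alpha})$, and we discard it. Until the last paragraph, graphs such as $H+u+w$ contain only the edges of $H$ and the rows.

Condition on $H$ and the row of $w$, and put $z'=C_{k-1}(H-f+w)$. For real $z$, let $R_z$ be the set of possible edges from $u$ to $H$, with their costs, that satisfy at least one of the following:
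\begin{itemize}
\item the edge is cheap;
\item it lies in a $k$-matching of $H+u+w$ of cost less than $z$;
\item it lies in a $(k-1)$-matching of $H-f+u$ of cost less than $z'$.
\end{itemize}
On $\cE$ we have $z'=C_{k-1}(G-f)$, and the row of $u$ avoids $R_z$ for $z=C_k(G)$. The sets $R_z$ are nested. So the row avoids one of intensity more than $(1+2\alpha)\log N$ with probability at most $N^{-1-2\alpha}$. Since $w$ has no cheap edge, this case contributes $O(N^{-2-\alpha})$. Let $\cE'$ be what remains of $\cE$.

Superpose an independent row on the row of $u$. Divide the resulting edges at random between $u$ and a new vertex $\tu$. This gives two independent rows. Given $\cE'$, with probability at least $N^{-1-2\alpha}/2$ both rows avoid $R_z$ and the two edges of $O$ at $u$ go to different vertices. Then none of the three rows has a cheap edge, and
\begin{align*}
X_1&:=C_k(H+u+w)-C_{k-1}(H)\ge T_k,\\
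X_2&:=C_k(H-f+u+\tu+w)-C_{k-1}(H-f+\tu)\le T_k-N^{-\alpha}.
\end{align*}
For the second inequality, note that $C_{k-1}(H-f+\tu)\ge z'$. Augmenting $M_{k-1}(G-f)$ along $O$ gives a $k$-matching of cost at most $z'+T_k-N^{-\alpha}$ that covers $u$, $\tu$ and $w$.

Now subtract $a$ from every cost in the three rows. The same comparisons show that afterwards $X_1\ge T_k-2a\ge1$ and $X_2\le T_k-2a-N^{-\alpha}$. So the interval $(X_2,X_1)\cap(0,\mu)$ has length at least $N^{-\alpha}$. Call this last event $\cE''$. Given that the three rows have no cheap edge, the shifted rows are independent unconditioned rows. Hence
\begin{equation}\label{EE}
\Pr(\cE')=O(N^{1+2\alpha}\cdot N^{-3+3\alpha})\,\Pr(\cE''),
\end{equation}
where $\Pr(\cE'')$ is computed for unconditioned rows.

Finally add independent edges among $u,\tu,w$, to obtain a Poisson graph $G^+$ on $N+1$ vertices. Given $\cE''$, the cheapest edge $uw$ has its cost in $(X_2,X_1)$ with probability $\Omega(N^{-1-\alpha})$. It then belongs to $M_k(G^+-\tu)$ but not to $M_k(G^+-f)$.

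Add a further vertex to $G^+$ if its order is odd. By Lemma \ref{paths}, both of these matchings cost at most $\mu$ more than the cheapest perfect matching, so they are good. By Lemma \ref{unique} they differ in $O(N^{0.98}\log N)$ edges in expectation. By symmetry, they differ on the pair $uw$ with probability $O(N^{-1.02}\log N)$. Thus $\Pr(\cE'')=O(N^{\alpha-0.02}\log N)$. Now \eqref{EE} proves the lemma, since $7\alpha<0.02$.
\end{proof}

We have shown that there is an absolute constant $0<\delta_0\le\alpha/2$ such that
$$\Delta(N,k)-\Delta(N,k-1)\le O((j+1)N^{-\delta_0})\qquad\text{for }j\le N^{\alpha/4}.$$
Put $\theta=\delta_0/4$, and let $k_0$ be the largest integer with $N-2k_0\ge N^\theta$. Lemmas \ref{excess} and \ref{bulk} give $\Delta(N,k_0)=O(N^{-\theta-\delta})$. The later increments add at most $O(N^{2\theta-\delta_0})=O(N^{-2\theta})$. Since $\Delta\ge0$, this proves Lemma \ref{endgame}, and with it Theorems \ref{th1} and \ref{th2}.\qed

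\section{Proof of Theorem \ref{th3}}
Take $N=n$. Couple the new costs monotonically with the exponential ones, and multiply both by $n$. An edge of exponential cost $\xi=O(\mu)$ then has new cost
$$\xi-\frac{1+\beta}{2n}\,\xi^2+O(\mu^3/n^2).$$
For $G_{n,p}$, give absent edges infinite cost and first multiply all costs by $p$. The distribution function becomes $p(1-e^{-x/p})$, which is the case $\beta=-1/p$.

Let $M$ and $M'$ be optimal perfect matchings for the exponential costs and the new costs. On the event of Lemma \ref{paths}, both exist and use only edges with $\xi=O(\mu)$. The complement of this event is negligible, by the finite variance and the Cauchy--Schwarz inequality.

Write $Q(M)=n^{-1}\sum_{e\in M}\xi_e^2$. Up to $O(\mu^3/n)$, the new optimum minus the old one lies between $-\frac{1+\beta}2Q(M')$ and $-\frac{1+\beta}2Q(M)$. Also, the exponential cost of $M'$ exceeds that of $M$ by $O(\mu^2)$, so $M'$ is good.

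Let $M''$ be the optimum for the exponential costs at price $s=0.99\log n$. By Lemma \ref{clock} it is typically good as well. Lemma \ref{unique} therefore gives $\E Q(M)\simeq\E Q(M')\simeq\E Q(M'')$.

An inserted edge $fg$ belongs to $M''$ exactly when its cost is less than $v_f^G+v_g^{G-f}$. Let $V,V'$ be independent with $\Pr(V>x)=1/(1+e^x)$. By the Mecke formula and Lemma \ref{field},
$$\E Q(M'')=\frac1{n^2}\sum_{f<g}\frac{\E(v_f^G+v_g^{G-f})_+^3}{3}\simeq\frac12\int_0^\infty x^2\,\Pr(V+V'>x)\,dx.$$
For $x>0$ we have $\Pr(V+V'>x)=\sum_{i\ge1}(ix-1)e^{-ix}$. So the right-hand side is $2\zeta(3)$. Undoing the scaling, the expected optimum changes by $-(1+\beta)\zeta(3)/n+O(n^{-1-\delta})$. Theorem \ref{th3} now follows from Theorem \ref{th1}.\qed

\section{Final remarks}
The term of index $r$ in \eqref{kappa} counts, with a suitable weight, the $r$-cycles that the cheapest augmenting path would close if a vertex could be used twice. This agrees with the reading of the replica formula in \cite{LPS}.

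The exponent $\delta$ given by the proof is very small. It is predicted in \cite{PR,LPS} that the next term has order $n^{-3/2}$ and comes from cycles of length about $\sqrt n$. Our estimates do not reach this scale, and we leave that term open. It would also be interesting to extend Theorem \ref{th3} to the whole range $np\gg\log^2n$ of \cite{FJ}, and to find the $1/n$ term for the travelling salesperson problem.

\end{document}
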